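# Quartic theta coefficients and toric periods of the Jacobi theta function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Fourier coefficients, signs included, of Kubota's theta series on the fourfold cover of $\mathrm{SL}(2)$ over any number field containing $\sqrt{-1}$. Locally, we attach to a pair of Whittaker functionals a functional on the theta representation of the fourfold cover of $\mathrm{Sp}(4)$, and evaluate it on spherical vectors. Globally, we identify a Rankin–Selberg convolution of two quartic theta series with a toric period of an Eisenstein series on the double cover. Comparing residues expresses each coefficient through the quotient of a toric period of the Jacobi theta function by a central quartic Hecke $L$-value. A twisting argument covers the case where this central value vanishes.

## 1. Introduction

Let $F$ be a number field containing the $n$-th roots of unity. Kubota [Ku] defined the theta series of order $n$ as a residue of an Eisenstein series on the $n$-fold cover of $\mathrm{SL}_2$. Its Fourier coefficients are residues of Dirichlet series formed from Gauss sums of order $n$, and one would like to evaluate them.

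For $n=2$ one recovers the Jacobi theta function. For $n=3$, Patterson [P1] proved that the coefficients are cubic Gauss sums. For $n\ge4$, the periodicity and Hecke relations of Kazhdan–Patterson [KP] leave infinitely many coefficients undetermined.

For $n=4$, Suzuki [Su] reduced the problem to squarefree indices. Patterson [P2] conjectured that the square of the coefficient at a prime is twice a normalized quartic Gauss sum, and Eckhardt–Patterson [EP] refined the conjecture. Friedberg–Ginzburg [FG] found supporting evidence by descent. Recently, de Faveri–Dunn–Hoffstein [FDH] obtained a sharp lower bound for the mean square of the coefficients. Their evaluation is recorded as an open problem there and in [DDHL]. Even Patterson's conjecture predicts each coefficient only up to sign, and we know of no earlier formula for the sign.

In this paper we evaluate the coefficients for $n=4$. The formula is linear in the coefficient, and its other ingredients are the Jacobi theta function and a Hecke $L$-value.

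We now give the precise statements. Assume $\mu_4\subset F$ and fix an embedding $\mu_4\subset\mathbb C^\times$. Let $(\ ,\ )_v$ be the quartic Hilbert symbol, normalized so that $(\varpi,u)_v$ is the residue symbol of the unit $u$ when $v$ is odd. Fix a non-trivial character $\psi$ of $F\backslash\mathbb A$, and use self-dual additive measures.

Let $S$ be a finite set of places containing those above $2\infty$ and those where $\psi$ is ramified, such that $\mathcal O_S$ is principal. Places outside $S$ are denoted by $p$. Let $V_S$ be the finite-dimensional space of functions $\xi$ on $F_S^\times$ such that
$$\xi(ux)=(x,u)_S\,\xi(x)\quad\text{whenever } u\in\mathcal O_S^\times \text{ or } u\in F_S^{\times2}.$$
Let $\langle\xi,\xi'\rangle$ be the mean value of $\xi\overline{\xi'}$, and put $(\rho(y)\xi)(x)=(y,x/y)_S\,\xi(x/y)$. For $0\ne c\in\mathcal O_S$, Kubota's series is
$$D_c(s,\xi)=\sum_{0\neq n\in\mathcal O_S/\mathcal O_S^\times}\frac{g(c,n)\,\xi(n)}{|n|_S^{1+s}},\qquad g(c,n)=\sum_{u\bmod n}\Big(\frac un\Big)_4\psi_S\Big(\frac{cu}{n}\Big).$$
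The $c$-th coefficient of the quartic theta series is the vector $\tau_c\in V_S$ defined by
$$\operatorname{Res}_{s=1/4}D_c(s,\xi)=\langle\xi,\tau_c\rangle .$$
By enlarging $S$ we may assume $c\in\mathcal O_S^\times$; formula (3.2) leads back to the smaller set. Put
$$\Gamma_c=\int_{F_S}|y|_S^{-3/4}\,\overline{\psi_S(cy)}\,\rho(y)\,dy,\qquad \kappa=\frac{\operatorname{Res}_{s=1}\zeta^S(s)}{\zeta^S(2)}.$$
The integral is a principal value. Its matrix entries are finite combinations of Tate's local gamma factors. As a preliminary step (Corollary 3.3) we show that
$$\langle\xi,\tau_c\rangle\,\tau_c=\tfrac{\kappa^2}{8}\,\Gamma_c\,\xi\qquad(c\in\mathcal O_S^\times).\tag{1.1}$$
Thus $\tau_c\neq0$ is a local condition, and what has to be found is the phase of $\tau_c$.

Let $a,b\in\mathcal O_S^\times$, and assume that $m=b/a$ is not a square. Let $\chi=\prod_v(m,\cdot)_v$, and consider the norm one torus of $F(\sqrt m)$:
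$$T=\left\{\begin{pmatrix}x&my/a\\ ay&x\end{pmatrix}:x^2-my^2=1\right\}\subset \mathrm{SL}_2 .$$
We use the measure $|dy/x|$ on $T(F_S)$ and give each $T(\mathcal O_p)$ volume one. Let $\omega$ be the Weil representation of the double cover on $\mathcal S(\mathbb A)$ in which $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ acts by $\psi(xr^2/2)$.

There is a unique genuine automorphic character $\eta$ of the double cover of $T(\mathbb A)$ with the following property. At every split $p\notin S$, in coordinates diagonalizing $T$, the representation $\omega_\chi=\eta\omega$ is $\phi(r)\mapsto\chi(t)|t|^{1/2}\phi(tr)$. This is the usual splitting over $\mathrm U(1)$ attached to $\chi\circ\mathrm{Nm}$ (see [Kd], and Proposition 3.5).

Choose $\beta\in C_c^\infty(T(F_S))$ of integral one. Smoothing the Dirac mass $\delta_0$ on $F_S$ gives a Schwartz function
$$\phi_\beta=\Big(\int\beta(t)\,\omega_\chi(t)^{-1}\delta_0\,dt\Big)\otimes\bigotimes_{p\notin S}1_{\mathcal O_p}.$$
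The toric period of the Jacobi theta function is
$$P(a,b)=\int_{T(F)\backslash T(\mathbb A)}\ \sum_{r\in F}\omega_\chi(t)\phi_\beta(r)\,dt .$$
It is independent of $\beta$, as one sees by comparing two choices with their convolution. Our main result is the following.

**Theorem 1.1** (proved in §3.4). *If $\tau_a$ and $\tau_b$ are non-zero, then*
$$L^S(\tfrac12,\bar\chi)\,\langle\tau_a,\tau_b\rangle=\frac{\kappa^2}{8}\,P(a,b).$$
*Equivalently, by (1.1), $\;P(a,b)\,\tau_b=L^S(\tfrac12,\bar\chi)\,\Gamma_b\,\tau_a$.*

Our second result concerns the scalar coefficients that appear in Patterson's conjecture. Let $\gamma_v(c)\in\{\pm1\}$ be the Weil index of $\psi_v(cx^2)$, and let $\sharp m$ be the number of prime factors of $m$ in $\mathcal O_S$.

**Theorem 1.2** (proved in §3.5). *Fix $a\in\mathcal O_S^\times$ with $\tau_a\ne0$. Let $m\in\mathcal O_S$ be a squarefree non-unit which is a fourth power in $F_S$. Then*
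$$\operatorname{Res}_{s=1/4}D_{am}(s,\cdot)=\tau(m)\,|m|_S^{-1/8}\operatorname{Res}_{s=1/4}D_a(s,\cdot)$$
*for a scalar $\tau(m)$. It vanishes unless $\gamma_p(am)=1$ for all $p\mid m$, a condition which always holds when $m$ is prime. Under this condition $|\tau(m)|^2=2^{\sharp m}$ and*
$$\tau(m)\,L^S(\tfrac12,\bar\chi)=\frac{|m|_S^{1/8}}{\operatorname{tr}\Gamma_a}\,P(a,am),$$
*where $P$ is formed with the set $S\cup\{p\mid m\}$.*

Our last result removes any non-vanishing assumption on the central value.

**Theorem 1.3** (proved in Appendix A). *For $a,b$ as in Theorem 1.1, there are a prime $c\in\mathcal O_S\cap F_S^{\times2}$ and a squarefree $d\in\mathcal O_S$ such that Theorem 1.1 applies to $(ac,bcd^2)$ and $S\cup\{p\mid cd\}$, with both sides non-zero. That identity determines $\tau_b$ explicitly from $\tau_a$.*

Hence, once one non-zero coefficient is normalized, all the others are determined. The answer is a quotient of two analytic quantities; we do not obtain a finite sum as in the cubic case.

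**Remark 1.4.** The period $P(a,b)$ is real. Indeed $\eta$ is real by uniqueness, and $\phi(r)\mapsto\overline{\phi(ir)}$ commutes with $\omega$ and fixes $\delta_0$. Also $\operatorname{tr}\Gamma_a>0$ by (1.1). So for a prime $m$ with $L=L^S(\frac12,\bar\chi)\ne0$,
$$\tau(m)=\sqrt2\ \operatorname{sgn}\big(P(a,am)\big)\,\frac{|L|}{L}.$$
Squaring gives twice the conjugate of the root number of $\bar\chi$, which is the quartic Gauss sum predicted by Patterson.

**Remark 1.5.** Absolute squares of $\mathrm U(1)$ theta integrals are known to be central Hecke $L$-values; see Rodriguez Villegas–Zagier [RZ] and Yang [Ya]. In our situation the corresponding value is $|L(\frac12,\chi)|^2$. Theorem 1.1 concerns the sign that is lost on squaring.

We end the introduction with an outline of the proof. Twice we integrate a product of two theta series against an Eisenstein series. We regularize these integrals following Zagier [Za], as is done for products of metaplectic theta series in [CFS, §3.2] and [FDH].

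- The first integral, of Shimura's type [Sh], involves a quartic and a quadratic theta series. It has a double pole, whose leading coefficient gives (1.1).
- The second involves two quartic theta series, and pairs the coefficients of indices $ac$ and $bc$ as $c$ varies. The constant terms produce a pole whose residue contains $L^S(\frac12,\bar\chi)\langle\tau_a,\tau_b\rangle$.
- These products of two coefficients are Siegel coefficients of the theta series on the fourfold cover of $\mathrm{Sp}_4$ studied by Leslie [Le]. Invariance under the Siegel Levi subgroup turns the second integral into a toric period of an Eisenstein series on the double cover. The residue of that Eisenstein series is the Jacobi theta function.

## 2. Local functionals

In this section $F$ is a completion of our number field. The *unramified case* means that $F$ is non-archimedean with odd residue cardinality $q$ and that $\psi$ has conductor $\mathcal O$. We then fix a uniformizer $\varpi$ and give $\mathcal O^\times$ volume one. At complex places we use smooth vectors, and identities proved for $K$-finite vectors are extended by continuity. We write $\psi_c(x)=\psi(cx)$. Note that $-1$ is a square and that $(t,t)=(t,-1)=(t,2)^2$.

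### 2.1. Metaplectic groups

Let $G=\mathrm{SL}_2\supset B=AN$. The fourfold cover $\tilde G$ contains the canonical lifts $n(x)$ and $n^-(x)$ of the upper and lower unipotent matrices. Put
$$w(t)=n(t)n^-(-1/t)n(t),\qquad w_0=w(-1),\qquad h(t)=w(t)w_0.$$
The Steinberg relations [St] give
$$\begin{gathered}h(t)h(u)=(t,u)h(tu),\qquad w_0h(t)=h(1/t)w_0,\\ w_0n(x)=n(-1/x)h(1/x)n^-(1/x),\qquad n^-(y)=n(1/y)h(-1/y)w_0^{-1}n(1/y).\end{gathered}\tag{2.1}$$
We regard genuine objects of the double cover as objects on which $\zeta\in\mu_4$ acts by $\zeta^2$.

Let $V$ be the irreducible genuine unitary representation of $\tilde A$ on which every $h(t^2)$ acts trivially. Write $\rho(t)$ for the action of $h(t)$. Then
$$\rho(t)\rho(u)=(t,u)\rho(tu),\qquad\rho(1/t)=\rho(t),\qquad\rho(t)^2=(t,-1).$$
In the unramified case, $K=G(\mathcal O)$ lifts to the group generated by $n(\mathcal O)$ and $n^-(\mathcal O)$. The space $V$ then has an orthonormal basis $e,\rho(\varpi)e$, with $e$ fixed by $\rho(\mathcal O^\times)$.

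Put $\nu_c(t)=\gamma(c)\gamma(ct)=\nu_1(t)(c,t)^2$. The Weil representation $\omega_c$ is given by
$$\begin{gathered}\omega_c(n(x))\phi(r)=\psi(cxr^2)\phi(r),\qquad \omega_c(h(t))\phi(r)=\nu_c(t)|t|^{1/2}\phi(tr),\\ \omega_c(w(t))\phi(r)=\gamma(ct)|2ct|^{1/2}\int\phi(y)\psi(2ctry)\,dy .\end{gathered}$$
Thus $\omega=\omega_{1/2}$. By the uniqueness of $V$, there is an antilinear bijection $\iota$ of $V$ with $\iota\rho(t)=\nu_1(t)\rho(t)\iota$. In the unramified case we take $\iota e=e$.

Let $\widetilde{\mathrm{Sp}}_4$ be the fourfold Matsumoto cover. The roots $2e_1$, $2e_2$ and $e_1-e_2$ give homomorphisms $g\mapsto g_1,g_2,g_0$ from $\tilde G$. The first two have commuting images, and the third factors through the double cover. Let $U=\{\mathbf u(X):X={}^tX\}$ be the Siegel unipotent radical. We have
$$n_0(r)h_1(t)=h_1(t)n_0(r/t),\qquad n_0(r)h_2(t)=h_2(t)n_0(rt),\qquad h_0(t)=h_1(t)h_2(t)^{-1}.\tag{2.2}$$
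For the last identity, note that $h_1(t)$ conjugates $w(1)_0$ to $w(t)_0$, while $w(1)_0$ conjugates $h_1(t)$ to $h_2(t)$.

### 2.2. Preliminaries on theta representations

Let $I(s)$ be the space of smooth $f:\tilde G\to V$ with $f(n(x)h(t)g)=|t|^{1+s}\rho(t)f(g)$. Define, by analytic continuation,
$$M(s)f(g)=\int f(w_0n(x)g)\,dx,\qquad J_c(f)=\int f(w_0n(x))\overline{\psi(cx)}\,dx .$$
We use the following standard facts; see [KP, §§I.2–I.3] and [BJ].

- The image $\theta$ of $M(1/4)$ is the unique irreducible subrepresentation of $I(-1/4)$.
- The map $J_c:I(s)\to V$ is entire in $s$ and surjective. In the non-archimedean case, every $\psi_c$-Whittaker functional on $\theta$ factors through $J_c$.

By a *$\psi_c$-functional* we mean a linear form on $I(-1/4)$ that factors through $J_c$. For $f\in I(-1/4)$, the function $f(w_0n(x))$ is square integrable and $c\mapsto J_c(f)$ is its Fourier transform. From (2.1) we get
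$$J_c(h(t)f)=|t|^{1-s}\rho(t)J_{ct^2}(f),\qquad J_c(M(\tfrac14)f)=\Gamma_cJ_c(f),\tag{2.3}$$
where $\Gamma_c$ is the local factor of the operator in §1. The second identity holds because $M(s)f(w_0n(x))=\int|y|^{s-1}\rho(y)f(w_0n(x-y))\,dy$.

In the unramified case, let $f_s^\circ$ be the spherical vector with $f_s^\circ(1)=e$, and put $f^\circ=f^\circ_{-1/4}$. For a unit $c$ put
$$\mathfrak g(c)=q^{-1/2}\sum_{u\in(\mathcal O/\varpi)^\times}(\varpi,u)\overline{\psi(cu/\varpi)} .$$

**Lemma 2.1.** *We have $M(s)f_s^\circ=\frac{\zeta(4s)}{\zeta(4s+1)}f_{-s}^\circ$ and*
$$J_c(f_s^\circ)=\begin{cases}e+q^{-s-1/2}\mathfrak g(c)\rho(\varpi)e,&\operatorname{val}c=0,\\ (1+\gamma(c)q^{-2s-1/2})\,e,&\operatorname{val}c=1.\end{cases}$$
*For such $c$, let $W$ be a $\psi_c$-functional and write $W(g)=W(gf^\circ)$. Then $W(h(t))=0$ for $t\notin\mathcal O$, and $W(h(\varpi^2)h(t))=q^{-3/2}W(h(t))$ for $t\in\mathcal O$. Moreover $W(h(\varpi))$ equals $q^{-1}\overline{\mathfrak g(c)}\,W(1)$ in the first case and $0$ in the second.*

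*Proof.* The function $f_s^\circ(w_0n(x))$ equals $e$ on $\mathcal O$. For $x=u\varpi^{-j}$ with $u$ a unit and $j\geq1$, it equals $q^{-j(1+s)}(\varpi,u)^j\rho(\varpi^j)e$. This gives the formula for $M(s)$. For $k=\operatorname{val}c\ge0$ it also gives
$$J_c(f_s^\circ)=e+(1-q^{-1})\sum_{0<j\le k,\ 4\mid j}q^{-js}e+q^{-(k+1)s-1}\sum_{u}(\varpi,u)^{k+1}\,\overline{\psi(cu\varpi^{-k-1})}\,\rho(\varpi^{k+1})e,$$
while $J_c(f_s^\circ)=0$ for $k<0$.

Now take $s=-1/4$. Then $J_{c\varpi^4}(f^\circ)=qJ_c(f^\circ)$ for $k\ge0$, and $J_c(f^\circ)=0$ for $k=3$. For a unit $c$ we find
$$\rho(\varpi)J_{c\varpi^2}(f^\circ)=\rho(\varpi)e+q^{1/4}\overline{\mathfrak g(c)}\,e=q^{1/4}\overline{\mathfrak g(c)}\,J_c(f^\circ).$$
The claims on $W$ follow from (2.3). ∎

In $\mathrm{Sp}_4$ take the Borel subgroup whose unipotent radical is generated by $U$ and the elements $n_0^-(x)$. Consider the principal series of functions $\Phi:\widetilde{\mathrm{Sp}}_4\to V\otimes V$ with
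$$\Phi(h_1(t_1)h_2(t_2)g)=|t_1|^{1+s_1}|t_2|^{2+s_2}\,\rho(t_1)\otimes\rho(t_2)\,\Phi(g).$$
The theta representation $\Theta$ is the image of the long intertwining operator from $(s_1,s_2)=(\frac14,\frac34)$ to $(-\frac14,-\frac34)$. It is irreducible. The operator can be factored so as to end with $M(1/4)$. Hence $g'\mapsto\Phi(g'_1g)$ lies in $\theta\otimes V$ for every $\Phi\in\Theta$.

In the unramified case we need two more facts.

- **(Θ1)** On the Jacquet module of $\Theta$ for the standard parabolic with Levi subgroup $G_1\times A_2$, the element $h_2(t^2)$ acts by $|t^2|^{5/4}$ [Le, §3.4].
- **(Θ2)** $\Theta$ has no Whittaker functional with respect to an additive character of conductor $\mathcal O$.

The second is a case of [Ga, Theorem 1.1]. That theorem says here that a Whittaker functional can exist only if some free Weyl orbit in $(\frac12+\mathbb Z)^2$ remains free modulo the lattice spanned by $(2,2)$ and $(2,-2)$. No orbit does, because one of $z_1\pm z_2$ is even for every $z\in(\frac12+\mathbb Z)^2$.

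### 2.3. Fourier–Jacobi functionals

Fix $m\in F^\times$. Let $W$ be a $\psi_\alpha$-functional and $W'$ a $\psi_{m\alpha}$-functional. For $\Phi\in\Theta$, let $\Phi^W(g)\in V$ be the result of applying $W\otimes1$ to $g'\mapsto\Phi(g'_1g)$. Then $\Phi^W(\mathbf u(X)g)=\psi(\alpha X_{11})\Phi^W(g)$. For $\phi\in\mathcal S(F)$ put
$$\mathbf F(g)=\int_F\Phi^W(n_0(r)g_2)\,\omega_{-\alpha}(g)\phi(r)\,dr .$$
By (2.2),
$$\mathbf F(n(x)h(t)g)=|t|^{3/4}\nu_\alpha(t)\rho(t)\mathbf F(g).\tag{2.4}$$
Therefore $f=\rho(\alpha)\iota\mathbf F$ belongs to $I(-1/4)$. We define
$$\mathcal L(\alpha,W,W';\Phi,\phi)=|\alpha|^{-1/4}\,\overline{W'(h(\alpha)^{-1}f)} .$$

**Lemma 2.2.** *Let $W^t=W\circ h(t)$. Then*
$$\mathcal L\big(\alpha t^2,W^t,W'^{\,t};\Phi,\phi(t^2\cdot)\big)=\nu_2(t)|t|^{-2}\,\mathcal L\big(\alpha,W,W';h_0(t)\Phi,\phi\big).$$

*Proof.* Let $\mathbf F',f'$ belong to the data on the left, and $\mathbf F,f$ to the data on the right. We have $\Phi^{W^t}(g)=\Phi^W(h_1(t)g)$, and $\phi\mapsto\phi(t\,\cdot)$ intertwines $\omega_{-\alpha}$ with $\omega_{-\alpha t^2}$. So (2.2) gives
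$$\mathbf F(g)=\nu_\alpha(t)|t|^{3/2}\,\mathbf F'(gh(t)^{-1}).$$
Since $\rho(\alpha t^2)=(\alpha,t)^2\rho(\alpha)$, we get $f'=\nu_1(t)|t|^{-3/2}h(t)f$. It remains to use $h(t)h(\alpha t^2)^{-1}h(t)=(t,t)h(\alpha)^{-1}$ and $\nu_1(t)(t,t)=\nu_2(t)$. ∎

### 2.4. Unramified calculations

Assume we are in the unramified case and that $m$ is a unit. Put $\chi=(m,\cdot)$. Throughout this subsection, either $\operatorname{val}\alpha=0$, or $\operatorname{val}\alpha=1$ and $m$ is a square. Let $\Phi^\circ$ be the spherical vector with $\Phi^\circ(1)=e\otimes e$.

**Lemma 2.3.** *Suppose $\gamma(\alpha)=1$. Then $\mathcal L(\alpha,W,W';\Phi^\circ,\phi)$ depends only on the even part of $\phi$, and*
$$\mathcal L(\alpha,W,W';\Phi^\circ,1_{\alpha^{-1}\mathcal O})=|\alpha|^{-1}\,W(f^\circ)\overline{W'(f^\circ)}.$$

*Proof.* Invariance under $U(\mathcal O)$ forces $(\Phi^\circ)^W(n_0(r))=0$ unless $\alpha r^2\in\mathcal O$, that is, unless $r\in\mathcal O$. Hence
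$$\mathbf F(k)=W(f^\circ)\,e\int_{\mathcal O}\omega_{-\alpha}(k)\phi(r)\,dr\qquad(k\in K).$$
This proves the first claim, and the second when $\alpha$ is a unit.

Let $\operatorname{val}\alpha=1$ and $\phi=1_{\alpha^{-1}\mathcal O}$. By (2.3),
$$J_{m\alpha}(h(\alpha)^{-1}f)=q^{5/4}\,\iota\int_F\mathbf F(w_0n(x))\,\psi(mx/\alpha)\,dx .$$
The function $\phi$ is fixed by $n^-(\varpi\mathcal O)$. So for $|x|>1$ we have $\mathbf F(w_0n(x))=|x|^{-3/4}\nu_\alpha(x)\rho(x)\mathbf F(1)$. This is constant on cosets of $1+\varpi\mathcal O$, while $\operatorname{val}(mx/\alpha)\le-2$. Thus the range $|x|>1$ contributes nothing. The range $x\in\mathcal O$ contributes
$$q^{-1/2}W(f^\circ)\,e\int_{\alpha^{-1}\mathcal O}\int_{\mathcal O}\psi\big(x(m/\alpha-\alpha y^2)\big)\,dx\,dy=2q^{-1/2}W(f^\circ)\,e .$$
Since $J_{m\alpha}(f^\circ)=2e$, we obtain $J_{m\alpha}(h(\alpha)^{-1}f)=q^{3/4}\,\overline{W(f^\circ)}\,J_{m\alpha}(f^\circ)$. ∎

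For a symmetric matrix $Q$ write $Q[g]={}^tgQg$. Let $T_\alpha\subset G$ be the stabilizer of
$$Q_\alpha=\operatorname{diag}(\alpha,-m/\alpha).$$
Put $r_\alpha=0$ if $\alpha$ is a unit, and $r_\alpha=\sqrt m/\alpha$ otherwise. Then $Q_\alpha[n(r)]$ is integral exactly for $r\in\pm r_\alpha+\mathcal O$.

Let $\eta$ be a genuine character of the double cover of $T_\alpha$, trivial on its intersection with $n(r_\alpha)Kn(r_\alpha)^{-1}$. When $m$ is a square, call $\eta$ *standard* if $\eta(gh(t)g^{-1})=\nu_2(t)\chi(t)$ whenever $gAg^{-1}=T_\alpha$. This is the condition of §1.

Let $\mathcal I(s)$ be the space of scalar functions with $\Xi(n(x)h(t)g)=\nu_2(t)|t|^{1+s}\Xi(g)$. Let $\Xi^\circ_s$ be its normalized spherical vector.

**Lemma 2.4.**

1. *Let $\operatorname{val}\alpha=1$ and $\gamma(\alpha)=1$. Suppose that some left $\eta$-equivariant function $\Lambda$ on $\tilde G/K$ satisfies $\Lambda(n(r_\alpha))=\Lambda(n(-r_\alpha))\ne0$. Then $\eta$ is standard.*
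2. *If $\eta$ is standard or $m$ is not a square, then*
$$\int_{T_\alpha}\Xi_s^\circ(t\,n(r_\alpha))\,\eta(t)\,dt=L(s+1,\bar\chi)\cdot\begin{cases}1+\chi(\varpi)q^{-1-s},&\operatorname{val}\alpha=0,\\1+\gamma(\alpha),&\operatorname{val}\alpha=1.\end{cases}$$

*Proof.* If $m$ is not a square, then $T_\alpha\subset K$ and $\bar\chi(\varpi)=-\chi(\varpi)$. Both sides of (2) are then $1$.

Otherwise put $y=-\alpha/(2\sqrt m)$ and $g=n(\sqrt m/\alpha)n^-(y)\in n(r_\alpha)K$. Then $Q_\alpha[g]$ is antidiagonal, so $T_\alpha=gAg^{-1}$. Also $\nu_2(y)=\gamma(\alpha\sqrt m)$. This equals $1$ if $\operatorname{val}\alpha=0$, and $\gamma(\alpha)\chi(\varpi)$ if $\operatorname{val}\alpha=1$.

(1) By (2.1), $gh(1/y)=n(-r_\alpha)h(-1)w_0^{-1}n(y)\in n(-r_\alpha)K$. Hence $\eta(gh(1/y)g^{-1})=1$, which is the standard value. As $y$ is a uniformizer, $\eta$ is standard.

(2) By (2.1), $\Xi_s^\circ(gh(\varpi^j))=\Xi_s^\circ(h(\varpi^j)n^-(y\varpi^{2j}))$ equals
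$$\nu_2(\varpi^j)\,q^{-j(1+s)}\quad(j\ge0),\qquad \nu_2(\varpi^j)\,\nu_2(y)\,q^{(j+\operatorname{val}\alpha)(1+s)}\quad(j<0).$$
Multiply by $\nu_2(\varpi^j)\chi(\varpi)^j$ and sum over $j$. ∎

Finally, Lemma 2.1 gives two Mellin transforms. For a unit $c$ and a $\psi_c$-functional $W$,
$$\int_{\mathcal O}\overline{W(h(t))}\,\rho(t)e\,|t|^{s-1/2}d^\times t=\overline{W(1)}\,\zeta(2s+\tfrac12)\,J_c(f_s^\circ).\tag{2.5}$$
For $W,W'$ as in §2.3, using $\overline{\mathfrak g(\alpha)}\mathfrak g(m\alpha)=\chi(\varpi)$ when $\alpha$ is a unit,
$$\int W(h(t))\overline{W'(h(t))}\,|t|^{s-1}d^\times t=W(1)\overline{W'(1)}\,\zeta(2s+1)\begin{cases}1+\chi(\varpi)q^{-1-s},&\operatorname{val}\alpha=0,\\1,&\operatorname{val}\alpha=1.\end{cases}\tag{2.6}$$

## 3. Global periods

We return to the number field $F$. On $F_S^\times$ we use $d^\times t=dt/|t|$. Then $F^\times\backslash\mathbb A^1$ has volume $R=\operatorname{Res}_{s=1}\zeta^S(s)$. Note that $|2c|_S=1$ and $\prod_{v\in S}\gamma_v(c)=1$ for $c\in\mathcal O_S^\times$.

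### 3.1. Preliminaries on theta series

The genuine automorphic functions on $\tilde A(\mathbb A)$ invariant under all $h(t^2)$ form an irreducible representation, by the Stone–von Neumann theorem (cf. [KP, §§0.3, II.1]). They are therefore the functions $\lambda(\rho(t)\xi)$, where $\xi\in\otimes'_vV_v$ and $\lambda$ is a fixed $\rho(F^\times)$-invariant functional. We normalize $\iota=\otimes\iota_v$ so that $\lambda(\iota\xi)=\overline{\lambda(\xi)}$.

The rule $\xi(x)=\lambda(\rho(x)^{-1}\xi\otimes e^S)$ identifies $\otimes_{v\in S}V_v$ with the space $V_S$ of §1. Under this identification,
$$\int_{F^\times\backslash\mathbb A^1}\lambda(\rho(t)\xi)\,\overline{\lambda(\rho(t)\xi')}\,d^\times t=R\,\langle\xi,\xi'\rangle.\tag{3.1}$$
Expanding the local integrals as in Lemma 2.1 gives $D_c(s,\xi)=\lambda\big(\xi\otimes\bigotimes_{p\notin S}J_c(f^\circ_{s,p})\big)$. In particular, for $S'\supset S$,
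$$\langle\xi,\tau_c^S\rangle=\Big\langle\xi\otimes\bigotimes_{p\in S'\setminus S}J_c(f^\circ_{1/4,p}),\ \tau_c^{S'}\Big\rangle.\tag{3.2}$$

Let $E(f_s)$ be the Eisenstein series attached to $\lambda\circ f_s$. Let $\theta$ be the space of its residues at $s=1/4$. The constant term $\varphi_N=\lambda\circ f$ identifies $\theta$ with $\otimes'_v\theta_v$. Write $W_c(\varphi)$ for the $\psi_c$-Fourier coefficient of $\varphi$ at the identity. If $f_s$ is spherical outside $S$ and $\varphi=\operatorname{Res}E(f_s)$, then
$$W_c(\varphi)=\langle J_c(f_S),\tau_c\rangle,\qquad \varphi_N=\tfrac\kappa4\,\lambda\big(M(\tfrac14)f_S\otimes f^{\circ S}\big).\tag{3.3}$$

We shall use the following consequence of the spectral decomposition for covering groups [MW].

**(R)** *Let $\varphi$ be a smooth genuine function of uniform moderate growth on $G(F)\backslash\tilde G(\mathbb A)$ with $\varphi_N\in\lambda\circ I(-1/4)$. Then $\varphi$ is the sum of an element of $\theta$ and a cuspidal function.*

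Indeed, $\varphi$ is square integrable, and its non-cuspidal part is a Casimir eigenfunction because its constant term is. That part is therefore residual, and its exponent places it in $\theta$.

The next lemma is the regularization of [Za]. Put $\mathrm{ht}(n(x)h(t)k)=|t|$.

**Lemma 3.1.** *Let $\mathcal F$ be a smooth $K$-finite function on $G(F)\backslash\tilde G(\mathbb A)$. Suppose that $\mathcal F-\mathcal F_0$ decreases rapidly on Siegel sets, where $\mathcal F_0$ is a $K$-finite function on $B(F)N(\mathbb A)\backslash\tilde G(\mathbb A)$, homogeneous of degree $1+s_0>1$ under $\mathbb R_{>0}$. Let $\varepsilon$ be an $\mathbb R_{>0}$-invariant automorphic form on $\tilde A(\mathbb A)$, such that $\mu_4$ acts on $\mathcal F$ and $\varepsilon$ by inverse characters. Put*
$$Z(s)=\int_{F^\times\backslash\mathbb A^\times}(\mathcal F_N-\mathcal F_0)(h(t))\,\varepsilon(t)\,|t|^{s-1}d^\times t,$$
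$$C(s)=\int_{F^\times\backslash\mathbb A^1}\int_{\mathbb A}(\mathcal F_0\,\mathrm{ht}^{s-s_0})(h(1/t)w_0n(x))\,\varepsilon(t)\,dx\,d^\times t .$$
*Both functions continue meromorphically. The order of the pole of $Z(s)-C(s)/(s-s_0)$ at $s_0$ is at most that of the Eisenstein series induced from $\varepsilon|\cdot|^s$.*

*Proof.* For large $X$, subtract $\sum_{\delta\in B(F)\backslash G(F)}(\mathcal F_0\,1_{\mathrm{ht}>X})(\delta g)$ from $\mathcal F$. The result $\mathcal F^X$ is rapidly decreasing.

Take the distributional section supported on $\tilde B(\mathbb A)$ with value $\varepsilon|\cdot|^{1+s}$, and project it to the finitely many relevant $K$-types. Let $E(s)$ be the Eisenstein series of the resulting flat section. Unfolding for large $\operatorname{Re}s$, and using the adjoint formula for the intertwining operator, we find
$$\int\mathcal F^XE(s)=Z(s)+\frac{X^{s+s_0}}{s+s_0}\,C_0-\frac{X^{s_0-s}}{s-s_0}\,C(s)$$
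with a constant $C_0$. The poles of the left side and of $C(s)$ are no worse than those of $E(s)$. ∎

### 3.2. Coefficients in one square class

**Proposition 3.2.** *Let $c\in\mathcal O_S^\times$. Let $\varphi$ be a $K^S$-fixed vector, either in $\theta$ or in an irreducible cuspidal representation $\pi$ with $\pi_p\cong\theta_p$ for all $p\notin S$. Write $\varphi_N=\lambda(f\otimes f^{\circ S})$, so that $f=0$ in the cuspidal case. Then*
$$W_c(\varphi)\,\tau_c=\tfrac\kappa2\,J_c(f).$$

*Proof.* We may assume that $\varphi$ is $K$-finite. Let $\phi\in\mathcal S(F_S)$ be $K$-finite and vanish to high order on the coordinate hyperplanes. Extend it by $1_{\mathcal O_p}$ outside $S$. For $\xi\in V_S$, apply Lemma 3.1 with
$$\mathcal F(g)=\varphi(g)\sum_{r\in F}\omega_{-c}(g)\phi(r),\qquad s_0=\tfrac14,\qquad\varepsilon(t)=\nu_c(t)\overline{\lambda(\rho(t)\xi)} .$$
The Eisenstein series has a simple pole at $1/4$. So $Z(s)$ and $C(s)/(s-\frac14)$ have the same coefficient of $(s-\frac14)^{-2}$.

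The sum over $r\neq0$ unfolds $Z(s)$ to an integral over $\mathbb A^\times$. By (2.5),
$$Z(s)=\zeta^S(2s+\tfrac12)\int_{F_S^\times}\phi(t)\,W_c(h(t)\varphi)\,\overline{D_c(\bar s,\rho(t)\xi)}\,|t|^{s-1/2}d^\times t .$$
The coefficient in question is therefore
$$\frac R2\int_{F_S^\times}\phi(t)\,\big\langle W_c(h(t)\varphi)\,\tau_c,\ \rho(t)\xi\big\rangle\,|t|^{-1/4}d^\times t .$$

In $C(s)$, the place $p$ contributes
$$e+\int_{|x|>1}|x|^{-1-s}\nu_c(x)\rho(x)e\,dx=\frac{\zeta_p(4s)}{\zeta_p(4s+1)}\,e.$$
By (3.1), the same coefficient equals
$$\frac{R\kappa}4\Big\langle\int_{F_S}f(w_0n(x))\int_{F_S}\phi(t)\overline{\psi(cxt^2)}\,dt\,dx,\ \xi\Big\rangle .$$
By continuity the two expressions agree for all $\phi\in C_c^\infty(F_S^\times)$. For such $\phi$, the double integral is
$$\int\phi(t)J_{ct^2}(f)\,dt=\int\phi(t)\,\rho(t)^{-1}J_c(h(t)f)\,|t|^{-1/4}d^\times t .$$
As $\phi$ and $\xi$ are arbitrary, the proposition follows. ∎

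Put $\ell_v(c)=J_c(\theta_v)\subset V_v$. By (2.3), $\ell_v(ct^2)=\rho(t)\ell_v(c)$. For $p\notin S$, Lemma 2.1 shows that $\ell_p(c)\neq0$ when $c$ is a unit. When $\operatorname{val}_pc=1$, it shows that $\ell_p(c)\ne0$ exactly if $\gamma_p(c)=1$, since $f^\circ$ generates $\theta_p$.

**Corollary 3.3.** *Identity (1.1) holds. For $c\in F^\times$, the functional $W_c$ is non-zero on $\theta$ if and only if all $\ell_v(c)$ are non-zero. In that case:*

1. *each $\ell_v(c)$ is a line, and $\tau_c$ spans $\otimes_{v\in S}\ell_v(c)$ whenever $c\in\mathcal O_S^\times$;*
2. *$W_c$ is a product of local $\psi_c$-functionals, each unique up to a scalar on $\theta_v$;*
3. *$W_c$ vanishes on every irreducible cuspidal $\pi$ with $\pi_p\cong\theta_p$ for almost all $p$.*

*Proof.* For (1.1), substitute (3.3) into Proposition 3.2 and use (2.3) and the surjectivity of $J_c$. For the rest, apply the proposition with arbitrarily large $S$. It says that $\otimes_{v\in S}J_c$ has rank at most one on $\otimes_{v\in S}\theta_v$, and that $W_c(\varphi)\tau_c=0$ for $\varphi\in\pi$. ∎

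### 3.3. Siegel coefficients on $\mathrm{Sp}_4$

Let $\Theta$ be the space of double residues at $(\frac14,\frac34)$ of the Borel Eisenstein series on $\widetilde{\mathrm{Sp}}_4(\mathbb A)$; see [Le], [MW]. The Gindikin–Karpelevich factors are $\zeta^S(z)/\zeta^S(z+1)$ with $z=4s_1,\ 2s_2-2s_1,\ 2s_1+2s_2,\ 4s_2$. So only the long Weyl element contributes to the constant term of the residue. This constant term identifies $\Theta$ with $\otimes'_v\Theta_v$ through $\lambda\otimes\lambda$. Put
$$\Phi_Q(g)=\int_{U(F)\backslash U(\mathbb A)}\Phi(\mathbf u(X)g)\,\overline{\psi(\operatorname{tr}QX)}\,dX .$$

**Proposition 3.4.** *Let $\alpha,m\in F^\times$. Suppose that $W_\alpha=\otimes W_v$ and $W_{m\alpha}=\otimes W'_v$ are non-zero on $\theta$. Then, for pure tensors,*
$$\int_{\mathbb A}\Phi_{Q_\alpha}(n_0(r))\,\phi(r)\,dr=\prod_v\mathcal L(\alpha,W_v,W'_v;\Phi_v,\phi_v),$$
*and this form is not identically zero.*

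*Proof.* Consider the Fourier–Jacobi coefficient [Ik]
$$\mathrm{FJ}(g)=\sum_{\beta\in F}\int_{\mathbb A}\Phi_{\operatorname{diag}(\alpha,\beta)}(n_0(r)g_2)\,\omega_{-\alpha}(g)\phi(r)\,dr .$$
It is the integral of $\Phi$ against a theta function over the Heisenberg group with center $N_1$. So it is left $G(F)$-invariant and of uniform moderate growth. The term indexed by $\beta$ is its $\psi_\beta$-coefficient. Thus the left side of the proposition is the conjugate of $W_{m/\alpha}(\overline{\mathrm{FJ}})$.

We first compute the constant term. By (Θ2) at one place, $\Theta$ has no Whittaker coefficients. Hence $\Phi_{\operatorname{diag}(\alpha,0)}$ is left invariant under $n_0^-(\mathbb A)$. It is therefore the $\psi_\alpha$-coefficient on $\tilde G_1$ of the constant term of $\Phi$ along the parabolic in (Θ1).

On $\tilde G_1$, that constant term is orthogonal to cusp forms, because $\Phi$ is a residue of a Borel Eisenstein series. So it lies in $\theta$ by (R). We obtain $\Phi_{\operatorname{diag}(\alpha,0)}=\lambda(\otimes\Phi_v^{W_v})$, and
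$$\overline{\mathrm{FJ}}_N=\overline{\lambda(\otimes\mathbf F_v)}=\lambda(\otimes f_v),\qquad f_v=\rho(\alpha)\iota\mathbf F_v .$$
By (R), $\overline{\mathrm{FJ}}=\varphi+\varphi_0$, where $\varphi\in\theta$ corresponds to $\otimes f_v$ and $\varphi_0$ is cuspidal.

Next suppose that an irreducible cuspidal $\pi$ occurs in $\varphi_0$. Let $p$ be a place where all data are unramified. The Jacquet module of $\bar\pi_p$ is non-zero, and it is a quotient of the $UN_0$-coinvariants of $\Theta_p\otimes\omega_{-\alpha}$.

As a $UN_0$-module, $\omega_{-\alpha}$ is compactly induced from the character $\overline{\psi(\alpha X_{11})}$ of $U$. So $\Phi\otimes\phi\mapsto\int\phi(r)n_0(r)\Phi\,dr$ identifies these coinvariants with the $(U,\psi(\alpha X_{11}))$-coinvariants of $\Theta_p$. On the latter, $n_0^-(F_p)$ acts trivially by (Θ2). By (Θ1) and the calculation giving (2.4), $h(t^2)$ then acts on the Jacquet module of $\pi_p$ by $|t^2|^{3/4}$. Hence $\pi_p$ embeds in $I_p(-1/4)$, and $\pi_p\cong\theta_p$.

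Now Corollary 3.3(3) gives $W_{m/\alpha}(\varphi_0)=0$. Since $W_{m/\alpha}(\varphi)=W_{m\alpha}(h(\alpha)^{-1}\varphi)$, the formula follows. Finally, the forms $\varphi$ span a non-zero invariant subspace of the irreducible space $\theta$. So $W_{m/\alpha}$ does not vanish on all of them. ∎

From now on $a,b,m$ are as in Theorem 1.1, so that $T=T_a$. We view $\Phi_Q$ as a function on $\tilde G(\mathbb A)$ through $g\mapsto g_0$. Then $\Phi_Q(\delta g)=\Phi_{Q[\delta]}(g)$ for $\delta\in G(F)$. If $\Phi$ is spherical at $p$, then $\Phi_Q(g)=0$ unless $Q[g_p]$ is integral.

Let $\mathcal C$ be a set of squarefree representatives in $\mathcal O_S$ for $(F^\times\cap F_S^{\times2})/F^{\times2}$. Call $c\in\mathcal C$ *good* if $\gamma_p(ac)=\gamma_p(bc)=1$ for all $p\mid c$. By Corollary 3.3, this means that $W_{ac}$ and $W_{bc}$ are both non-zero on $\theta$. If $c$ is good, then $m$ is a square at every $p\mid c$. So $c$ is a norm from $F(\sqrt m)$, by Hasse's theorem.

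Whenever $c\in\mathcal C$ is a norm, choose $g_c\in G(F)$ with $Q_{ac}[g_c]=Q_a$. Write $c=u^2$ in $F_S$, and put
$$y_c=h(u)^{-1}\prod_{p\mid c}n(r_{ac,p})\in\tilde G(\mathbb A).$$
The form $Q_{ac}[y_c]$ equals $Q_a$ at $S$. At each $p\notin S$ it is unimodular of determinant $-m$, hence $K_p$-equivalent to $Q_a$. Therefore
$$g_c^{-1}y_c\in t_cK^S\quad\text{for some } t_c\in\tilde T(\mathbb A).$$

For good $c$, Corollary 3.3(2) provides a scalar $\mathcal A(c)$ such that, for all $K^S$-fixed $\varphi,\varphi'\in\theta$,
$$W_{ac}(\varphi)\,\overline{W_{bc}(\varphi')}=\mathcal A(c)\,W_a(h(u)\varphi)\,\overline{W_b(h(u)\varphi')}.\tag{3.4}$$

**Proposition 3.5.** *The character $\eta$ of §1 exists and is unique. It is unramified outside $S$ and trivial on each $h(-1)_v$. For good $c$,*
$$\mathcal A(c)=2^{\sharp c}\,|c|_S^{-1}\,\nu_2(u)\,\eta(t_c).$$

*Proof.* Let $\phi$ tend to the Dirac mass in Proposition 3.4. We see that $\Phi\mapsto\Phi_{Q_a}(1)$ is a non-zero product of local functionals. By Lemma 2.3, its factors outside $S$ are non-zero on $\Phi^\circ$.

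The product is $T(F)$-invariant, so each factor is an eigenvector for $T(F)$. By weak approximation, each factor is an eigenvector for $\tilde T(F_v)$. Thus $\Phi_{Q_a}(tg)=\eta(t)\Phi_{Q_a}(g)$ for an automorphic character $\eta$, unramified outside $S$. The central element $h_0(-1)$ acts trivially on $\Theta_v$, so $\eta(h(-1)_v)=1$.

Let $p\notin S$ be split. By Dirichlet's theorem there is $c\in\mathcal C$, divisible by $p$ and by exactly one other prime, with $\gamma_p(ac)=1$. Then $\gamma_p(bc)=1$ too, and the product formula for Weil indices shows that $c$ is good.

Proposition 3.4 and Lemma 2.3 now show that, for suitable $\Phi$, the restriction of $\Phi_{Q_{ac}}$ to $\tilde G(F_p)$ satisfies the hypothesis of Lemma 2.4(1), for the conjugate of $\eta_p$ by $g_c$. So $\eta_p$ is standard. Uniqueness holds because a Hecke character of $F(\sqrt m)$ that is trivial at almost all split places is trivial.

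Finally let $c$ be any good element, and let $\Phi$ be spherical outside $S$. Apply Proposition 3.4, with $\alpha=ac$, to $h_0(u)^{-1}\Phi$ and the function $\phi_S(u^2\cdot)\otimes\bigotimes_p1_{c^{-1}\mathcal O_p}$. Use Lemma 2.2 at $S$ and Lemma 2.3 outside $S$, and let $\phi_S\to\delta_0$. The result is
$$\int_{\mathbb A^S}\Phi_{Q_{ac}}(h(u)^{-1}n(r))\,dr=\nu_2(u)\,|c|_S\,\mathcal A(c)\,\Phi_{Q_a}(1).$$
In each variable $r_p$, the integrand is even, $\mathcal O_p$-periodic and supported on $\pm r_{ac,p}+\mathcal O_p$. So the left side is $2^{\sharp c}\Phi_{Q_{ac}}(y_c)=2^{\sharp c}\eta(t_c)\Phi_{Q_a}(1)$. ∎

### 3.4. Toric periods of Eisenstein series

For large $\operatorname{Re}s$ put
$$\mathcal D(s)=\sum_{c\text{ good}}\mathcal A(c)\,|c|_S^{(1-s)/2}\prod_{p\nmid c}\big(1+\chi(\varpi_p)q_p^{-1-s}\big).$$
We compute its residue at $s=1/2$ in two ways.

**Proposition 3.6.** *The function $\mathcal D$ is meromorphic, with at most a simple pole at $1/2$, and*
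$$L^S(\tfrac32,\bar\chi)\operatorname{Res}_{s=1/2}\mathcal D(s)=2^{-|S|}\,\frac8\kappa\,L^S(\tfrac12,\bar\chi)\,\langle\tau_a,\tau_b\rangle .$$

*Proof.* Let $\sigma$ be the automorphism of $\tilde G(\mathbb A)$ that lifts conjugation by $\operatorname{diag}(m,1)$. It preserves $G(F)$ and $K^S$, and
$$\sigma(n(x))=n(mx),\qquad\sigma(w(t))=w(mt),\qquad\sigma(h(t))=\chi(t)h(t).$$
Take $K^S$-fixed $\varphi,\varphi'\in\theta$ with $S$-components $f,f'$. Put
$$\mathcal Z(s)=\int_{F_S^\times}W_a(h(t)\varphi)\,\overline{W_b(h(t)\varphi')}\,|t|^{s-1}d^\times t .$$
At finite $v\in S$, choose $f_v'$ with $J_b(f'_v)\ne0$. By averaging over $N(F_v)$, choose $f_v$ with $J_a(f_v)\neq0$ and $y\mapsto J_y(f_v)$ supported very near $a$. At complex $v$, take $f_v$ spherical and $f'_v=f_v\circ\sigma$. Then $\mathcal Z$ is holomorphic and non-zero at $1/2$.

Apply Lemma 3.1 with $\mathcal F=\varphi\cdot\overline{\varphi'\circ\sigma^{-1}}$, $s_0=1/2$ and $\varepsilon=\bar\chi$. We have
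$$(\mathcal F_N-\mathcal F_0)(h(t))=\chi(t)\sum_{\alpha\in F^\times}W_\alpha(h(t)\varphi)\,\overline{W_{m\alpha}(h(t)\varphi')}.$$
Group the terms by square classes and unfold. Only the classes $ac$ with $c$ good survive. By (3.4) and (2.6),
$$Z(s)=\tfrac12\,\mathcal Z(s)\,\zeta^S(2s+1)\,\mathcal D(s).$$
The Eisenstein series here lives on $\mathrm{SL}_2$ itself and is regular at $1/2$. Hence $\operatorname{Res}_{s=1/2}Z(s)=C(1/2)$.

To compute $C$, note that
$$\sigma^{-1}\big(h(1/t)w_0n(x)\big)=\bar\chi(t)\,h(1/m)\,h(1/t)\,w_0n(x/m).$$
So we can apply (3.1). Since $\rho(x/m)e=\bar\chi(x)\rho(x)e$, the place $p$ contributes
$$1+\int_{|x|>1}\chi(x)|x|^{-1-s}dx=\frac{L_p(s,\bar\chi)}{L_p(s+1,\bar\chi)} .$$
Therefore
$$C(\tfrac12)=R\,\frac{L^S(\frac12,\bar\chi)}{L^S(\frac32,\bar\chi)}\int_{F_S}\big\langle f(w_0n(x)),\,f'(w_0n(x/m))\big\rangle\,dx .$$
By Plancherel's formula, the last integral is $\int\langle J_y(f),J_{my}(f')\rangle\,dy$. Substitute $y=at^2$, which is $2^{|S|}$ to one, and use (2.3) and Proposition 3.2. The integral becomes
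$$2^{-|S|}\int_{F_S^\times}\big\langle J_a(h(t)f),J_b(h(t)f')\big\rangle\,|t|^{-1/2}d^\times t=2^{-|S|}\,\frac4{\kappa^2}\,\langle\tau_a,\tau_b\rangle\,\mathcal Z(\tfrac12).$$
Cancel $\mathcal Z(1/2)$ and use $R=\kappa\,\zeta^S(2)$. ∎

**Proposition 3.7.** *We have $\;L^S(\frac32,\bar\chi)\operatorname{Res}_{s=1/2}\mathcal D(s)=2^{-|S|}\,\kappa\,P(a,b)$.*

*Proof.* Let $\Xi_s$ be a flat $K$-finite section of $\mathcal I(s)$, spherical outside $S$. At each finite $v\in S$, assume it is supported in the open set $\tilde B(F_v)\tilde T(F_v)$. Let $\mathcal E(\Xi_s)$ be its Eisenstein series.

The double cosets in $B(F)\backslash G(F)/T(F)$ correspond to the square classes represented by $Q_a$. Each has stabilizer $\{\pm1\}$. By the support condition,
$$\int_{T(F)\backslash T(\mathbb A)}\mathcal E(\Xi_s)\,\eta=\frac12\sum_{c\in\mathcal C\text{ a norm}}\ \int_{T(\mathbb A)}\Xi_s(g_ct)\,\eta(t)\,dt .$$
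Translate $t$ by $t_c$ and apply Lemma 2.4(2). The term of $c$ vanishes unless $c$ is good. In that case it equals
$$2^{\sharp c}\,\eta(t_c)\,\nu_2(u)\,|u|_S^{-1-s}\,L^S(s+1,\bar\chi)\prod_{p\nmid c}\big(1+\chi(\varpi_p)q_p^{-1-s}\big)\int_{T(F_S)}\Xi_s\eta .$$
By Proposition 3.5 we obtain
$$\int_{T(F)\backslash T(\mathbb A)}\mathcal E(\Xi_s)\,\eta=\tfrac12\,L^S(s+1,\bar\chi)\,\mathcal D(s)\int_{T(F_S)}\Xi_s\eta.\tag{3.5}$$

The residues of $\mathcal E$ at $s=1/2$ are the theta functions $\vartheta_\phi(g)=\sum_{r\in F}\omega(g)\phi(r)$ with $\phi$ even at every place. They are determined by their constant terms; see [GP].

For $\Xi\in\mathcal I_S(1/2)$ put
$$\phi_\Xi=\int_{B(F_S)\backslash G(F_S)}\Xi(g)\,\omega(g)^{-1}\delta_0\,dg,$$
where the measure is $dy$ in the coordinate $n^-(y)$. This is a continuous equivariant map to the smooth vectors $\mathcal S(F_S)$. Explicitly,
$$\phi_\Xi(r)=\int_{F_S}\Xi(n^-(y))\,\nu_2(y)\,|y|^{-1/2}\,\psi_S(-r^2/2y)\,dy .$$
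By (2.1), $\phi_\Xi(0)=\int\Xi(w_0n(x))\,dx$. The intertwining operator outside $S$ contributes $\zeta^S(2s)/\zeta^S(2s+1)$. Comparing constant terms gives
$$\operatorname{Res}_{s=1/2}\mathcal E(\Xi_s)=\tfrac\kappa2\,\vartheta_{\phi_\Xi},$$
with $\phi_\Xi$ extended by $1_{\mathcal O_p}$. So the residue of (3.5) reads
$$\kappa\int_{T(F)\backslash T(\mathbb A)}\vartheta_{\phi_\Xi}\,\eta=L^S(\tfrac32,\bar\chi)\operatorname{Res}_{s=1/2}\mathcal D(s)\int_{T(F_S)}\Xi\eta .$$

Both sides are continuous in $\Xi$, so $K$-finiteness can now be dropped. Since $\eta(h(-1)_v)=1$, we can choose $\Xi$ supported in $\tilde B(F_S)\tilde T(F_S)$ such that $\beta=\Xi\eta$ lies in $C_c^\infty(T(F_S))$ and has integral one.

The map $T(F_S)\to B(F_S)\backslash G(F_S)$ is $2^{|S|}$ to one onto its image. It preserves our measures locally, because $|a|_S=1$. Hence $\phi_\Xi=2^{-|S|}\phi_\beta$, and the left side equals $2^{-|S|}\kappa P(a,b)$. ∎

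*Proof of Theorem 1.1.* Compare Propositions 3.6 and 3.7. ∎

### 3.5. Squarefree coefficients

*Proof of Theorem 1.2.* Let $S'=S\cup\{p\mid m\}$. If $\gamma_p(am)=-1$ for some $p\mid m$, then $\tau_{am}=0$ by Corollary 3.3 and (3.2). If $m$ is prime, this is excluded by the product formula.

Assume now that all $\gamma_p(am)=1$. By Lemma 2.1, for $p\mid m$ the lines $\ell_p(a)$ and $\ell_p(am)$ are spanned by
$$j_p(a)=e+q_p^{-1/4}\mathfrak g(a)\rho(\varpi_p)e,\qquad j_p(am)=e .$$
For $c=a$ and $c=am$ we have $\langle J_c(f^\circ_{1/4}),j_p(c)\rangle=1+q_p^{-1}$. Also $\kappa_S/\kappa_{S'}=\prod_{p\mid m}(1+q_p^{-1})$. Thus Corollary 3.3(1) and (3.2) give
$$\frac{\tau_c^{S'}}{\kappa_{S'}}=\frac{\tau_c^S}{\kappa_S}\otimes\bigotimes_{p\mid m}j_p(c).$$
For $v\in S$ we have $\ell_v(am)=\ell_v(a)$. So $\tau^S_{am}$ is a multiple of $\tau^S_a$, and $\tau(m)$ exists. Since $\langle j_p(a),j_p(am)\rangle=1$, taking the trace of (1.1) gives
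$$\frac{8}{\kappa_{S'}^2}\,\langle\tau_a^{S'},\tau_{am}^{S'}\rangle=\tau(m)\,|m|_S^{-1/8}\operatorname{tr}\Gamma_a .$$
The character $\chi$ is ramified at each $p\mid m$, so $L^{S'}(s,\bar\chi)=L^S(s,\bar\chi)$. The formula now follows from Theorem 1.1 for $S'$.

Finally, $\Gamma_{am}=|m|_S^{-1/4}\Gamma_a$ on $V_S$. At $p\mid m$, the operator $\Gamma_{am}$ has rank one and maps $e$ to $2e$, by (2.3) and Lemma 2.1. The trace of (1.1) for $S'$ therefore gives $|\tau(m)|^2=2^{\sharp m}$. ∎

## Appendix A. Non-vanishing twists

**Lemma A.1.** *Every class in $F_S^\times/F_S^{\times2}$ contains a squarefree $d\in\mathcal O_S$ with $L(\frac12,\bar\chi\chi_d)\ne0$, where $\chi_d=\prod_v(d,\cdot)_v^2$.*

*Proof.* This is the familiar argument with Eisenstein series of half-integral weight. Consider the Eisenstein series on the double cover induced from $\nu_1\bar\chi$, at $s=0$. At almost all $p$, its local $\psi_d$-Whittaker integral is $1+\bar\chi\chi_d(\varpi_p)q_p^{-1/2}$. So its $\psi_d$-coefficient is a multiple of $L(\frac12,\bar\chi\chi_d)/L(1,\chi^2)$.

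At each finite $v\in S$, choose a non-zero section on the open cell whose Fourier transform is supported in the given class. The coefficients with $d$ outside this class then vanish. The series is non-zero, because the two parts of its constant term transform by different characters.

If all its non-constant coefficients vanished, it would be invariant under $N(\mathbb A)$ and $G(F)$, hence under $\tilde G(\mathbb A)$. This is impossible for a non-zero genuine function. So a suitable $d$ exists, and we multiply it by a square to make it squarefree. ∎

*Proof of Theorem 1.3.* For $v\in S$, the irreducibility of $V_v$ gives $d_v$ such that $\ell_v(a)$ is not orthogonal to $\rho(d_v)\ell_v(b)$. Choose $d$ in the class of $(d_v)$ as in Lemma A.1.

Let $p\mid d$ and take $\varpi_p=d$. For a unit $c$ at $p$, the vectors of §3.5 satisfy
$$\langle j_p(ac),\rho(d)j_p(bc)\rangle=q_p^{-1/4}\Big(\mathfrak g(ac)+(d,-1)_p\,\overline{\mathfrak g(bc)}\Big).$$
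This vanishes only if $\mathfrak g(ac)\mathfrak g(bc)=-(d,-1)_p$. The left side changes sign when $c$ is multiplied by a non-square unit. By Dirichlet's theorem, there is a prime $c\in\mathcal O_S\cap F_S^{\times2}$, prime to $d$, for which none of these inner products vanishes. The product formula shows that $c$ is good. At the place $c$, both $\ell(ac)$ and $\ell(bcd^2)$ equal $\mathbb Ce$.

Put $S'=S\cup\{p\mid cd\}$. Corollary 3.3 now gives $\langle\tau^{S'}_{ac},\tau^{S'}_{bcd^2}\rangle\ne0$. The character attached to this pair is $\chi\chi_d$. So Theorem 1.1 gives $P(ac,bcd^2)\ne0$.

It remains to recover $\tau_b$. Write $\Pi_{x,y}=\langle\,\cdot\,,\tau_x\rangle\tau_y$. The identity $W_{yd^2}=W_y\circ h(d)$ and (3.3) give $\tau_y=\rho(d)\tau_{yd^2}$ for $S'$-units $y$ and $d$. (This also settles the case where $b/a$ is a square.) By Theorem 1.1 and (1.1),
$$\Pi^{S'}_{ac,bc}=\frac{\kappa_{S'}^2}{8}\cdot\frac{L^{S'}(\frac12,\bar\chi\chi_d)}{P(ac,bcd^2)}\ \rho(d)\,\Gamma_{bcd^2}\,\Gamma_{ac}.$$
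Formula (3.2) gives $\Pi^S_{ac,bc}$ from this operator. By (3.3), (3.4) and Proposition 3.5,
$$\Pi^S_{ac,bc}=2\,|c|_S^{-1/4}\,\nu_2(u)\,\eta(t_c)\ \rho(u)^{-1}\,\Pi^S_{a,b}\,\rho(u).$$
This determines $\Pi^S_{a,b}$, and then $\tau_b=\Pi^S_{a,b}\,\tau_a/\langle\tau_a,\tau_a\rangle$. ∎
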